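\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}{Remark}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lbd}{\lambda}
\newcommand{\indic}[1]{\mathbf{1}_{\{#1\}}}

\title{The critical dimension of branching populations\\ with density-dependent drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a population on $\ZZ^d$ whose individuals branch independently at rate one, with a critical offspring law of index $1+\beta\in(1,2]$. When they move as independent simple random walks, it is classical that the population dies out locally for $d\le 2/\beta$, and in particular in the plane.

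We add a drift: a site holding $n$ individuals sends one of them to its right-hand neighbor at an extra rate $g(n)$. Reproduction is unchanged, so the family trees remain independent critical Bienaym\'e--Galton--Watson (BGW) trees. We prove that for every nondecreasing Lipschitz $g$ which is concave or convex but not linear, however small, the critical dimension drops to exactly $2/\beta-1$. Above this value no mass is lost and there is an equilibrium of every density. At or below it the only equilibrium is empty. Thus movement alone can stabilize a critical population in the plane. The proof compares currents through a monotone labeling of the individuals along the rows of the lattice.

We also prove that no finite-range movement rule with bounded mean jump rate and drift along one axis does better, that such rules without drift gain nothing, and that none of them works on the line. We end with two applications.
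\end{abstract}

\section{Introduction}

A basic obstacle in modeling a spatial population by a branching process is that critical branching has no equilibrium in low dimension. If individuals reproduce with mean one and move as independent simple random walks on the line or in the plane, the population gathers into ever rarer and denser clumps, and each bounded region becomes empty. This goes back to \cite{Daw,Kal}; see also \cite{BCG}. Population geneticists know it as Felsenstein's ``pain in the torus'' \cite{Fel,Kin}. For offspring laws of index $1+\beta$, the threshold for diffusive motion is $d=2/\beta$ \cite{GW}.

The usual remedy makes the mean number of offspring decrease with the local density \cite{Eth,BD}, at the price of losing the branching property of the genealogy. Keeping the mean equal to one and letting the branching rate depend on the local density does not help, by the results of \cite{BS} on binary branching. Our goal is to decide whether the third possibility, density-dependent \emph{movement}, can regulate a population whose reproduction is left entirely free.

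Our starting point is the monotone planar embedding of BGW genealogies of Lambert and Popovic \cite{LP}, a discrete form of the flow of subordinators of \cite{BLG}. There, individuals are labeled from left to right, and offspring numbers are attached to labels. One can read this embedding as a movement rule on the line which keeps the density exactly equal to one. However, it moves individuals over unbounded distances, and we will see that no rule of bounded range and bounded mean rate can keep a population alive on the line. In higher dimension the same labeling, used as a coupling, shows that a very simple local rule is enough.

Specifically, we let individuals perform independent simple random walks on $\ZZ^d$, and in addition we let a site with $n$ individuals send one of them in the direction $e_1$ at rate $g(n)$. If $g$ is linear, individuals are still independent and the threshold is unchanged. If $g$ is concave or convex and not linear, we prove that
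\[
\mbox{the population persists if and only if}\qquad d+1>2/\beta .
\]
For example, take critical binary branching on $\ZZ^2$, and let each occupied site push one individual to the right at some rate $\eps>0$. This system has equilibria of all densities, for every $\eps>0$. To our knowledge, no local interaction in the movement was previously known to change the critical dimension of a branching population.

The value of the threshold can be understood as follows. A family which survives for a time $t$ has about $t^{1/\beta}$ members. Diffusion spreads them over a volume $t^{d/2}$. A nonlinear drift carries dense and sparse regions at different speeds, so the available volume becomes $t\times t^{(d-1)/2}$. A related effect was predicted by Hwa and Kardar \cite{HK} for the Burgers equation with transverse diffusion and additive, nonconservative noise. Their renormalization group calculation gives the roughness exponent $(1-d)/(7-d)$, which is negative from dimension two on. Stationary solutions of multidimensional Burgers equations were constructed in \cite{Dun} for gradient forcing. In our setting the noise is nonconservative, depends on the state and may have infinite variance, and no invariant measure, dual process or closed moment equation is available.

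Our strategy is to follow the nonlinear part of the current. It vanishes under local extinction, so it suffices to bound it from below at all times. For one-dimensional attractive \emph{conservative} systems, it is well known that the order of partial sums is preserved and that currents can be studied by subadditivity \cite{Ros,BM}. Branching destroys this order under the usual site-by-site coupling. It preserves it if the branching events are attached to the ranks of the individuals in each row, as in \cite{LP}; labeling by rank also underlies the equation of \cite{Xio} for super-Brownian motion. We use this to compare the population at time $t$ with a fresh Poisson population of slightly smaller density. The loss of current is at most the mean length of a queue, which we show to be polynomially smaller than $t$ when $(d+1)\beta>2$. The losses are then summable over dyadic times, as in multiscale arguments with sprinkling such as \cite{Szn}.

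Section~\ref{sec2} contains the model, the main results and the proof of local extinction. Section~\ref{sec3} develops the monotone labeling, and Section~\ref{sec4} proves persistence. In the last section we specialize to the plane and describe the relatives of a typical individual.

\section{Branching with drift and the critical dimension}\label{sec2}

\subsection{The model}\label{secmodel}

We write $c,C$ for positive constants which may change from line to line, and which never depend on time or, in Sections~\ref{sec3} and \ref{sec4}, on the density. A \emph{row} is a set $x+\ZZ e_1\subset\ZZ^d$, and ``right'' means the direction $e_1$. We write $|x|$ for the $\ell^1$ norm, $\eta(I)=\sum_{x\in I}\eta(x)$ and $\langle\eta,w\rangle=\sum_x\eta(x)w(x)$.

Let $(\mu_k)_{k\ge0}$ be an offspring law with mean $1$, with $\mu_0>0$ and with generating function $f$. Set $\psi(\eps):=f(1-\eps)-(1-\eps)$. Since $(1-\eps)^k-1+k\eps=\eps\sum_{i<k}(1-(1-\eps)^i)$, we have, up to multiplicative constants,
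\begin{equation}\label{eqpsi}
\psi(\eps)\asymp\sum_{k\ge1}\mu_{k+1}\min(\eps k,\eps^2k^2),\qquad 0<\eps\le1 .
\end{equation}
Thus $\psi(\eps)\asymp\eps^{1+\beta}$ holds with $\beta=1$ if the variance is finite, and with $\beta\in(0,1)$ if $\sum_{j\ge k}\mu_j\asymp k^{-1-\beta}$.

Let $g:\ZZ_+\to\RR_+$ be nondecreasing and Lipschitz, with $g(0)=0$. For unit vectors $e$, set $r_{e_1}(n):=n+g(n)$ and $r_e(n):=n$ if $e\ne e_1$. The population $\eta_t\in\ZZ_+^{\ZZ^d}$ has generator
\begin{equation}\label{eqgen}
\begin{aligned}
LF(\eta)={}&\sum_x\eta(x)\sum_{k\ge0}\mu_k\bigl[F(\eta+(k-1)\delta_x)-F(\eta)\bigr]\\
&+\sum_x\sum_{|e|=1}r_e(\eta(x))\bigl[F(\eta-\delta_x+\delta_{x+e})-F(\eta)\bigr].
\end{aligned}
\end{equation}

The construction is the standard one \cite{LS,And}. For a finite population, \eqref{eqgen} defines a Markov chain, which does not explode because its total size is a critical continuous-time BGW process. Attach to each site and each kind of transition a Poisson process of marks $(t,u)\in\RR_+^2$, and perform the transition when $u$ is below its current rate. All rates are nondecreasing in the occupation number of the site, and a transition removes at most one individual from it. Hence processes run with the same marks preserve the pointwise order $\le$. With $\|\eta\|:=\sum_xe^{-|x|}|\eta(x)|$, Gronwall's inequality gives
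\begin{equation}\label{eqlip}
\EE\|\eta_t-\eta'_t\|\le e^{Ct}\|\eta_0-\eta_0'\|,
\end{equation}
first for ordered initial states, and then in general by using $\eta_0\wedge\eta_0'$ and $\eta_0\vee\eta_0'$. Increasing limits of finite populations now define a Markov process on $E:=\{\eta:\|\eta\|<\infty\}$. It is monotone, and it satisfies \eqref{eqlip} and Dynkin's formula for Lipschitz functions of finitely many coordinates.

We call a law \emph{homogeneous} if it is translation invariant with finite \emph{density} $\EE\eta(0)$. An \emph{equilibrium} is a homogeneous invariant law. We write $\PP_\theta$ for the law of the process started from i.i.d.\ Poisson occupation numbers with mean $\theta$. By Dynkin's formula, the density of a homogeneous law is conserved. Comparing two processes with the one started from the maximum of their initial states, we get, for a jointly homogeneous pair,
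\begin{equation}\label{eqcontr}
\EE(\eta_t(0)-\xi_t(0))^+\le\EE(\eta_0(0)-\xi_0(0))^+ .
\end{equation}
Homogeneous laws with bounded density are tight in $E$, since the sets $\{\sum_xe^{-|x|/2}\eta(x)\le M\}$ are compact. So the \emph{time averages} $T^{-1}\int_0^T\PP(\eta_t\in\cdot)\,dt$ have limit points as $T\to\infty$. By \eqref{eqlip} and the Krylov--Bogoliubov argument, these are equilibria. By Fatou's lemma, their density is at most the initial one.

\subsection{The critical dimension: Main results}

\begin{dfn}\label{dfnnonlin}
The drift $g$ is \emph{genuinely nonlinear} if
\[
g(n)=an+\sigma h(n),\qquad n\ge0,
\]
where $a\ge0$, $\sigma\in\{-1,1\}$, and $h$ is nondecreasing, not identically zero, and satisfies $h(n)/n\to0$.
\end{dfn}

Note that $h(0)=0$. Every concave or convex $g$ which is not linear is genuinely nonlinear, with $a=\lim_n(g(n+1)-g(n))$. So is every nonzero $g$ with $g(n)=o(n)$.

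\begin{theorem}\label{thmmain}
Let $g$ be genuinely nonlinear, let $\beta\in(0,1]$, and let $\eta_0$ have any homogeneous law with density $\theta>0$.
\begin{enumerate}
\item[(i)] If $\psi(\eps)\le C\eps^{1+\beta}$ and $(d+1)\beta>2$, then the family $(\eta_t(0);t\ge0)$ is uniformly integrable. In particular $\inf_{t\ge0}\PP(\eta_t(0)>0)>0$, and every limit point of the time averages is an equilibrium with density exactly $\theta$.
\item[(ii)] If $\psi(\eps)\ge c\,\eps^{1+\beta}$ and $(d+1)\beta\le2$, then
\begin{equation}\label{eqext}
\lim_{T\to\infty}\frac1T\int_0^T\PP(\eta_t(0)>0)\,dt=0 .
\end{equation}
In particular the only equilibrium is the empty one.
\end{enumerate}
\end{theorem}

Part (ii) is a special case of a statement on arbitrary movement. Let $R\subset\ZZ^d$ be finite. By a \emph{movement rule} we mean that individuals branch as before, while jumps from $x$ to $x+e$, $e\in R$, occur at adapted rates $c_t(x,e)$. These may depend on the whole past of the population and on additional randomness. Precisely, we require that $(\eta_t,c_t)$ be translation invariant in law for each $t$, that
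\[
\sup_{t\ge0}\EE\Bigl[\eta_t(0)+\sum_{e\in R}c_t(0,e)\Bigr]<\infty,
\]
and that Dynkin's formula hold for Lipschitz functions of finitely many coordinates, with the rates $c_t(x,e)$, $e\in R$, replacing $r_e(\eta(x))$ in \eqref{eqgen}. We say that the rule has \emph{$k$ drift directions}, $0\le k\le d$, if $\sum_ec_t(x,e)\,e$ always belongs to $\RR^k\times\{0\}^{d-k}$. The process \eqref{eqgen} has one drift direction.

\begin{theorem}\label{thmext}
Assume that $\psi(\eps)\ge c\,\eps^{1+\beta}$ with $\beta\in(0,1]$, and that $(d+k)\beta\le2$. Then \eqref{eqext} holds under every movement rule with $k$ drift directions.
\end{theorem}

\begin{proof}
Let $\nu$ be a limit point of the time averages. It is homogeneous, and it suffices to show that its density is zero.

For $\ell\ge1$, set $\ell_i:=\ell$ if $i\le k$ and $\ell_i:=\sqrt\ell$ if $i>k$. Then $V:=\prod_i\ell_i$ satisfies $V^\beta\le\ell$. Fix a smooth compactly supported $\varphi$ on $\RR^d$, with $\int\varphi=0$ and $\varphi=1$ on $[0,1]^d$. For $\delta>0$, define
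\[
w(x):=V^{-1}\varphi(x_1/\ell_1,\ldots,x_d/\ell_d),\qquad Z:=\langle\eta,w\rangle,\qquad \Psi(z):=\sqrt{\delta^2+z^2}.
\]
We apply Dynkin's formula to $\Psi(Z)$. Branching contributes
\[
B(\eta):=\sum_x\eta(x)\sum_{j\ge0}\mu_j\bigl[\Psi(Z+(j-1)w(x))-\Psi(Z)-\Psi'(Z)(j-1)w(x)\bigr],
\]
where we used criticality, and every term is nonnegative because $\Psi$ is convex. Again by convexity, and since $|\Psi'|\le1$, movement contributes at least
\[
-\sum_x\Bigl|\sum_{e\in R}c_t(x,e)\bigl(w(x+e)-w(x)\bigr)\Bigr| .
\]
In the Taylor expansion of the inner sum, the only first derivatives which appear are $\partial_iw$ with $i\le k$. These, and all second derivatives of $w$, are $O(1/(V\ell))$, and only $O(V)$ sites contribute. So the mean contribution of movement is at least $-C/\ell$, with $C$ independent of $\delta$ and $\ell$. Since $\EE\Psi(\langle\eta_t,w\rangle)$ is bounded in $t$, Fatou's lemma yields
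\begin{equation}\label{eqB}
\int B\,d\nu\le C/\ell .
\end{equation}

On $[-2\delta,2\delta]$ we have $\Psi''\ge c/\delta$. Hence, for $|z|\le\delta$ and all $y$,
\[
\Psi(z+y)-\Psi(z)-\Psi'(z)y\ge c\,\delta\min(|y|/\delta,\,y^2/\delta^2).
\]
Let $D:=\ZZ^d\cap\prod_i[0,\ell_i]$, on which $w=1/V$. When $\delta V\ge1$, we get from \eqref{eqpsi} that
\[
B(\eta)\ge c\,\delta\,\psi\Bigl(\frac1{\delta V}\Bigr)\eta(D)\indic{|Z|\le\delta}\ge\frac{c}{\delta^\beta\ell}\,\frac{\eta(D)}{V}\,\indic{|Z|\le\delta}.
\]
Let $\rho$ be the conditional expectation of $\eta(0)$ under $\nu$, given the translation invariant events. By the mean ergodic theorem, $\eta(D)/V\to\rho$ and $Z\to\rho\int\varphi=0$ in $L^1(\nu)$ as $\ell\to\infty$. Thus \eqref{eqB} gives $\int\rho\,d\nu\le C\delta^\beta$, and we let $\delta\to0$.
\end{proof}

\begin{rem}
We always have $\psi(\eps)\ge c\,\eps^2$. So on the line every movement rule leads to \eqref{eqext}, and in the plane so does every rule without drift, such as symmetric density-dependent dispersal.
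\end{rem}

\begin{rem}
Theorem~\ref{thmmain}(i) shows that Theorem~\ref{thmext} is sharp for $k=1$. We do not know whether it is sharp for $k\ge2$. We also make no claim that the equilibrium of a given density is unique.
\end{rem}

\section{From ranks to currents: The monotone labeling}\label{sec3}

\subsection{Definition of the coupling}

For $q:\ZZ^d\to\ZZ_+$, set
\[
T_q\zeta(x):=\zeta(x)+q(x-e_1)-q(x).
\]
This is the configuration obtained by carrying $q(x)$ individuals across each edge $(x,x+e_1)$.

\begin{dfn}
For finite configurations, we write $\zeta\preceq\eta$ if there is a bijection which sends each individual of $\zeta$ to an individual of $\eta$ in the same row, at the same site or to its right.
\end{dfn}

Label the individuals of each row $1,2,\ldots$ from left to right, breaking ties arbitrarily. If $\zeta\preceq\eta$, then the bijection which preserves rows and labels has the required property. Also, $\zeta\preceq\eta$ if and only if $\eta=T_q\zeta$ for some finitely supported $q\ge0$, and then $q(x)=\sum_{i\ge0}(\zeta-\eta)(x-ie_1)$.

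\begin{prop}\label{proporder}
If $\zeta_0\preceq\eta_0$ are finite, the two processes can be coupled so that $\zeta_t\preceq\eta_t$ for all $t$.
\end{prop}

\begin{proof}
Pair the individuals having the same row and label, and recompute the labels after each transition. The two members of a pair branch together at rate $1$, with the same number of offspring. They also take each of the $2d$ unit steps together at rate $1$. These transitions preserve the existence of a suitable bijection.

The extra jump from $x$ to $x+e_1$ occurs in both systems at rate $g(\zeta(x))\wedge g(\eta(x))$, and in one system alone at the remaining rate. A joint jump leaves $q$ unchanged, and a jump in $\eta$ alone increases $q(x)$ by one. A jump in $\zeta$ alone decreases $q(x)$ by one. Since $g$ is nondecreasing, it requires $\zeta(x)>\eta(x)$, and in that case
\[
q(x)=q(x-e_1)+\zeta(x)-\eta(x)\ge1 .
\]
So $q$ remains nonnegative. Each marginal has generator \eqref{eqgen}.
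\end{proof}

\subsection{Comparison of currents}

The next statement says that a population which starts ahead can lose no more current than its head start.

\begin{prop}\label{propcurrent}
Let $(\zeta_0,q)$ be jointly homogeneous, with $q\ge0$, and assume that $\eta_0:=T_q\zeta_0$ is nonnegative. Then, for all $t\ge0$,
\[
\int_0^t\EE g(\eta_s(0))\,ds\ge\int_0^t\EE g(\zeta_s(0))\,ds-\EE q(0).
\]
\end{prop}

\begin{proof}
Let $P_t$ be the semigroup of the simple random walk with rate $1$ in each direction, and $p_t(x)$ its transition probability from $x$ to $0$. Let $\varphi$ be the indicator function of $\{ie_1:i\ge1\}$, so that $P_t\varphi(x+e_1)-P_t\varphi(x)=p_t(x)$. For a finite initial state $\eta$, Dynkin's formula for $\langle\eta_s,P_{t-s}\varphi\rangle$ gives
\[
\EE_\eta\langle\eta_t,\varphi\rangle=\langle\eta,P_t\varphi\rangle+G(\eta),\qquad
G(\eta):=\int_0^t\sum_xp_{t-s}(x)\,\EE_\eta g(\eta_s(x))\,ds .
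\]
Since $\varphi$ is nondecreasing along rows, the left-hand side is nondecreasing for $\preceq$, by Proposition~\ref{proporder}. Summation by parts gives $\langle T_q\zeta-\zeta,P_t\varphi\rangle=\langle q,p_t\rangle$. Therefore, for finitely supported $\zeta,q\ge0$ with $T_q\zeta\ge0$,
\begin{equation}\label{eqG}
G(T_q\zeta)\ge G(\zeta)-\langle q,p_t\rangle .
\end{equation}

We extend this to $\zeta,q\in E$. For a box $\Lambda$, set $q^\Lambda:=q\mathbf 1_\Lambda$ and
\[
\zeta^\Lambda(x):=\bigl(\zeta(x)+q(x-e_1)\indic{x-e_1\notin\Lambda}\bigr)\mathbf 1_\Lambda(x).
\]
Then $T_{q^\Lambda}\zeta^\Lambda$ equals $T_q\zeta$ on $\Lambda$, and equals $q^\Lambda(\cdot-e_1)\ge0$ outside $\Lambda$. As $\Lambda\uparrow\ZZ^d$, we have $\zeta^\Lambda\to\zeta$ and $T_{q^\Lambda}\zeta^\Lambda\to T_q\zeta$ in $E$. Since $\sup_{s\le t}\sup_xe^{|x|}p_s(x)<\infty$, the function $G$ is continuous on $E$ by \eqref{eqlip}. So \eqref{eqG} holds on $E$. It remains to take expectations, using translation invariance and $\sum_xp_s(x)=1$.
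\end{proof}

\subsection{A queueing representation}

From now on, $g(n)=an+\sigma h(n)$ is genuinely nonlinear. To compare two populations $\eta$ and $\zeta$, we run along each row and regard the individuals of $\zeta$ as customers and those of $\eta$ as services. The stationary queue length is given by Loynes' formula \cite{Loy}.

\begin{prop}\label{propqueue}
Let $(\eta_0,\zeta_0)$ be jointly homogeneous, and set
\[
Q:=\sup_{n\ge0}\ \sum_{i=1}^n(\zeta_0-\eta_0)(-\sigma ie_1).
\]
Then, for all $t\ge0$,
\[
\int_0^t\EE h(\eta_s(0))\,ds\ge\int_0^t\EE h(\zeta_s(0))\,ds-\EE Q .
\]
\end{prop}

\begin{proof}
We may assume $\EE Q<\infty$. First let $\sigma=1$, and set $q(x):=\sup_{n\ge0}\sum_{i=0}^{n-1}(\zeta_0-\eta_0)(x-ie_1)$. Each $q(x)$ has the law of $Q$, and
\[
q(x)=\bigl(q(x-e_1)+\zeta_0(x)-\eta_0(x)\bigr)^+ .
\]
Hence $\eta'_0:=T_q\zeta_0$ satisfies
\[
0\le\eta_0'(x)=\min\bigl(\eta_0(x),\,\zeta_0(x)+q(x-e_1)\bigr)\le\eta_0(x).
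\]
The processes $\eta'$ and $\zeta$ have the same density, so the linear part of $g$ cancels in Proposition~\ref{propcurrent}, and
\begin{equation}\label{eqprime}
\int_0^t\EE h(\eta'_s(0))\,ds\ge\int_0^t\EE h(\zeta_s(0))\,ds-\EE Q .
\end{equation}
Since $h$ is nondecreasing and $\eta_0'\le\eta_0$, we also have $\EE h(\eta_s(0))\ge\EE h(\eta'_s(0))$.

If $\sigma=-1$, run the queue leftward. Set $q(x):=\sup_{n\ge0}\sum_{i=1}^n(\zeta_0-\eta_0)(x+ie_1)$ and
\[
\eta_0'(x):=\zeta_0(x)+q(x)-q(x-e_1)=\min\bigl(\eta_0(x),\,\zeta_0(x)+q(x)\bigr).
\]
Now $\zeta_0=T_q\eta_0'$. Since $g(n)=an-h(n)$, Proposition~\ref{propcurrent} with the roles exchanged gives \eqref{eqprime} again, and we conclude as before.
\end{proof}

\section{Persistence above the critical dimension}\label{sec4}

Throughout this section we assume that $\psi(\eps)\le C\eps^{1+\beta}$ and $(d+1)\beta>2$. In particular $d\ge2$.

\subsection{Lower deviations along a row}

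To bound the queue, we need to know that segments of a row are rarely underpopulated. Let $p^\perp_t$ be the transition function of the simple random walk on $\ZZ^{d-1}$, with rate $1$ in each direction, and set
\[
\pi(t):=p^\perp_{t/2}(0),\qquad A(t):=1+\int_0^t\pi(s)^\beta\,ds .
\]
By Fourier inversion, $p^\perp_\tau(j)\le\pi(t)\le1$ for all $j$ and all $\tau\ge t/2$, and $\pi(t)\le C(1+t)^{-(d-1)/2}$.

\begin{prop}\label{proplaplace}
There is $C_0$ such that, for all $\theta>0$, $t\ge0$, $\lbd\in(0,1/2]$ and every finite subset $I$ of a row,
\[
\EE_\theta\,e^{-\lbd\eta_t(I)}\le\exp\Bigl(-\lbd\theta|I|\bigl(1-C_0\lbd^\beta A(t)\bigr)\Bigr).
\]
\end{prop}

\begin{proof}
We bound this Laplace transform by the \emph{mean} of a slightly subcritical population. For $s\in[0,t]$, set $\eps=\eps(s):=\lbd\pi(t-s)\le1/2$. Let $\tilde\eta$ be the time-inhomogeneous process, with generator $\tilde L_s$, in which a site holding $n$ individuals
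\begin{itemize}
\item gains $k\ge1$ individuals at rate $\mu_{k+1}\,n\,(1-\min(1,\eps k))$;
\item sends one individual in direction $e$ at rate $(1-\eps)\,r_e(n)$;
\item loses one individual at rate $(1+\eps)\mu_0n+2\eps\sum_er_e(n)$.
\end{itemize}
These rates are nondecreasing and Lipschitz in $n$, so the monotone construction of Section~\ref{secmodel} applies. For finite $\eta$, set
\[
u(s,\eta):=\EE\bigl[\tilde\eta_t(I)\mid\tilde\eta_s=\eta\bigr],
\]
which solves $\partial_su+\tilde L_su=0$. We claim that
\begin{equation}\label{eqincr}
0\le u(s,\eta+\delta_x)-u(s,\eta)\le\pi(t-s).
\end{equation}
Indeed, run $\tilde\eta$ from $\eta+\delta_x$ and from $\eta$ with the same marks. The difference is nonnegative. Let $y_j$ be its mean total mass in row $j\in\ZZ^{d-1}$. Jumps along rows do not affect $y$, and jumps between rows have linear rates. Per extra individual, mass is gained at mean rate at most $\sum_kk\mu_{k+1}=\mu_0$ and lost at rate at least $\mu_0$. Hence $y'\le(1-\eps)\Delta y$, where $\Delta$ is the discrete Laplacian on $\ZZ^{d-1}$. By Duhamel's formula, $y_j(t)\le\sup_ip_\tau^\perp(i)$, with $\tau=\int_s^t(1-\eps(v))\,dv\ge(t-s)/2$. This proves \eqref{eqincr}.

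Now let $F:=e^{-\lbd u}$ and $\phi(z):=e^{-z}-1+z$. Then $\phi(z)\le z^2$ for $z\ge-1$, and $\phi(z)\le z$ for $z\ge0$. We have
\begin{equation}\label{eqsuper}
\frac{(\partial_s+L)F}{\lbd F}=(\tilde L_s-L)u+\sum\mathrm{rate}\times\frac{\phi(\lbd D)}{\lbd},
\end{equation}
where the sum is over the transitions of $L$, and $D$ is the corresponding increment of $u$. We check that the right-hand side is nonpositive, one transition at a time. At an occupied site $x$, write $D^-:=u(s,\eta)-u(s,\eta-\delta_x)$.

For a gain of $k$ individuals, $0\le\lbd D\le\eps k$ by \eqref{eqincr}. So $\phi(\lbd D)/\lbd\le\min(1,\eps k)D$, which is canceled by the reduction of the rate of this transition in $\tilde L_s$.

For a death, $D=-D^-$ and $\phi(\lbd D)/\lbd\le\eps D^-$. This is canceled by the additional loss rate $\eps\mu_0n$.

For a jump of rate $r=r_e(n)$, we have $D=D^+-D^-$, where $D^+:=u(s,\eta-\delta_x+\delta_{x+e})-u(s,\eta-\delta_x)$. Both $\lbd D^+$ and $\lbd D^-$ lie in $[0,\eps]$, so $\phi(\lbd D)/\lbd\le\eps(D^++D^-)$. The matching terms of $(\tilde L_s-L)u$ are
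\[
-\eps rD-2\eps rD^-=-\eps r(D^++D^-).
\]

Thus \eqref{eqsuper} is nonpositive. Since $F$ is bounded and $|\partial_sF|+|LF|\le C\eta(\ZZ^d)$, Dynkin's formula gives, for finite $\eta$,
\begin{equation}\label{eqfinite}
\EE_\eta\,e^{-\lbd\eta_t(I)}\le e^{-\lbd u(0,\eta)} .
\end{equation}

The same argument handles the initial condition. Let $\Pi_\theta$ be a Poisson configuration of density $\theta$ in a box $\Lambda$, built by arrivals at rate $\theta$ per site during the time interval $[0,1]$. The function
\[
v(s,\eta):=\EE\,u\bigl(0,\eta+\Pi_{(1-\lbd)\theta(1-s)}\bigr)
\]
solves the backward equation for arrivals at rate $(1-\lbd)\theta$. Its increments $D$ lie in $[0,1]$, so $\phi(\lbd D)/\lbd\le\lbd D$, which is canceled by the reduction of the arrival rate. Hence
\[
\EE\,e^{-\lbd u(0,\Pi_\theta)}\le\exp\bigl(-\lbd\,\EE u(0,\Pi_{(1-\lbd)\theta})\bigr).
\]
Combine this with \eqref{eqfinite} and let $\Lambda\uparrow\ZZ^d$. By monotone convergence,
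\[
\EE_\theta\,e^{-\lbd\eta_t(I)}\le e^{-\lbd|I|m(t)},
\]
where $m(s)$ is the density at time $s$ of $\tilde\eta$ started from a Poisson field of density $(1-\lbd)\theta$ on $\ZZ^d$. By translation invariance, jumps do not change $m$. So, by \eqref{eqpsi},
\[
m'(s)\ge-\Bigl(C\eps+\sum_{k\ge1}\mu_{k+1}\,k\min(1,\eps k)\Bigr)m(s)\ge-C\eps(s)^\beta m(s).
\]
It follows that $m(t)\ge(1-\lbd)\,\theta\exp(-C\lbd^\beta\int_0^t\pi^\beta)\ge\theta(1-C_0\lbd^\beta A(t))$.
\end{proof}

\subsection{Doubling the time}

\begin{prop}\label{propflux}
There is $\alpha\in(0,1)$ such that, for every large integer $n$, there is an equilibrium $\nu_n$ with
\[
\int\eta(0)\,d\nu_n\le(1+n^{-\alpha})\,n
\qquad\mbox{and}\qquad
\int h(\eta(0))\,d\nu_n\ge(1-n^{-\alpha})\,h(n)-n^{-\alpha}.
\]
\end{prop}

\begin{proof}
The assumption $(d+1)\beta>2$ reads $1-(d-1)\beta/2<\beta$. So there is $\gamma\in(0,1)$ such that $A(t)\le Ct^{\beta(1-\gamma)}$ for $t\ge1$. Set
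\[
b:=\beta\gamma/4,\qquad\lbd=\lbd_t:=t^{-1+\gamma/2},\qquad\kappa=\kappa_t:=t^{-b}.
\]
Then $\lbd\kappa\ge t^{-2}$ and $\lbd^\beta A(t)\le C\kappa^2$. For $t$ larger than some $t_0$, which does not depend on $\theta$, we have $\lbd\le\kappa/4$ and $C_0\lbd^\beta A(t)\le\kappa/4$. Proposition~\ref{proplaplace} then gives
\begin{equation}\label{eqlow}
\EE_\theta\,e^{-\lbd\eta_s(I)}\le e^{-\lbd\theta|I|(1-\kappa/4)},\qquad s\le t .
\end{equation}

Let $\theta\ge1$, and let $\zeta$ be a Poisson field of density $(1-\kappa)\theta$, independent of $\eta_t$. Since $e^\lbd-1\le\lbd(1+\lbd)$,
\[
\EE\,e^{\lbd\zeta(I)}\le e^{\lbd\theta|I|(1-3\kappa/4)} .
\]
Let $Q$ be the queue length of Proposition~\ref{propqueue} for the pair $(\eta_t,\zeta)$. Bounding a supremum by a sum, we get
\[
\EE\,e^{\lbd Q}\le\sum_{i\ge0}e^{-\lbd\kappa\theta i/2}\le1+\frac{2}{\lbd\kappa\theta}\le1+2t^2 .
\]
By Jensen's inequality, $\EE Q\le t^{1-\gamma/2}\log(1+2t^2)\le t\kappa_t$, after enlarging $t_0$ if necessary.

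Now define
\[
J(t,\theta):=\frac1t\int_0^t\EE_\theta\,h(\eta_s(0))\,ds,
\]
which is nondecreasing in $\theta$. The Markov property at time $t$ and Proposition~\ref{propqueue} give
\[
2tJ(2t,\theta)\ge tJ(t,\theta)+tJ(t,(1-\kappa_t)\theta)-t\kappa_t .
\]
Therefore
\begin{equation}\label{eqdouble}
J(2t,\theta)\ge J(t,(1-\kappa_t)\theta)-\kappa_t,\qquad t\ge t_0,\ \theta\ge1 .
\end{equation}
Set $K_t:=\sum_{i\ge0}\kappa_{2^it}=t^{-b}/(1-2^{-b})$. If $t\ge t_0$, $K_t\le1/2$ and $\theta\ge2$, we can iterate \eqref{eqdouble}, because all the densities involved are at least $(1-K_t)\theta\ge1$. We obtain
\begin{equation}\label{eqiter}
J(2^jt,\theta)\ge J(t,(1-K_t)\theta)-K_t,\qquad j\ge0 .
\end{equation}

Finally, take $\alpha:=b/4$, $t:=n^{1/3}$, $\theta:=(1+n^{-\alpha})n$ and $\theta':=(1-K_t)\theta$. Since $\kappa_t\le K_t=o(n^{-\alpha})$, for large $n$ we have $K_t\le n^{-\alpha}$ and $n\le(1-\kappa)\theta'$. By \eqref{eqlow} with $I=\{0\}$, for $s\le t$ and large $n$,
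\[
\PP_{\theta'}(\eta_s(0)<n)\le e^{-3\lbd\kappa\theta'/4}\le e^{-3n^{1/3}/4}\le n^{-\alpha}.
\]
So \eqref{eqiter} yields $J(2^jt,\theta)\ge(1-n^{-\alpha})h(n)-n^{-\alpha}$ for all $j$. Let $\nu_n$ be a limit point, as $j\to\infty$, of the time averages under $\PP_\theta$ over $[0,2^jt]$. It is an equilibrium with density at most $\theta$. Since $h(m)=o(m)$ and the time averages have density $\theta$, the variable $h(\eta(0))$ is uniformly integrable under them. Hence the lower bound passes to $\nu_n$.
\end{proof}

This already provides nonempty equilibria. To exclude any loss of mass, at any density, we need equilibria which almost dominate a given initial state.

\subsection{Dense equilibria}

\begin{prop}\label{propdense}
There is a sequence of equilibria along which $\eta(0)\to\infty$ in probability.
\end{prop}

\begin{proof}
We first show that $\liminf_n\nu_n(\eta(0)=0)=0$. If $h$ is bounded, Proposition~\ref{propflux} gives $\int h(\eta(0))\,d\nu_n\to\sup h>0$, and the claim follows from $h(0)=0$.

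If $h$ is unbounded, set $H(\delta):=\max_{m\ge0}(h(m)-\delta m)$ for $\delta>0$, and let $n=n(\delta)$ be a maximizer. The function $H$ is finite and convex, and $H'(\delta)=-n(\delta)$ almost everywhere. Both $H(\delta)$ and $n(\delta)$ tend to infinity as $\delta\downarrow0$. The function $m\mapsto H(\delta)+\delta m-h(m)$ is nonnegative, and it equals $H(\delta)$ at $m=0$. Integrating it against $\nu_n$ and using $h(n)=H(\delta)+\delta n$, we get
\[
\nu_n(\eta(0)=0)\le\frac{2\delta n^{1-\alpha}}{H(\delta)}+n^{-\alpha}\Bigl(1+\frac1{H(\delta)}\Bigr).
\]
Suppose that $\delta n^{1-\alpha}\ge cH(\delta)$ for all small $\delta$. With $p:=1/(1-\alpha)>1$, this gives $-H'/H^{p}\ge c^p\delta^{-p}$ almost everywhere near $0$. The left-hand side is integrable at $0$ and the right-hand side is not, a contradiction. This proves the claim.

Now let $\nu$ run through a sequence of equilibria with $\nu(\eta(0)=0)\to0$. We prove by induction on $m$ that $\nu(\eta(0)\le m)\to0$. For a bounded function $F$ of finitely many coordinates, $\int LF\,d\nu=0$. In other words, the mean rate of increase of $F$ equals its mean rate of decrease. Recall that transitions originating from a site $x$ have total rate at most $C\eta(x)$, and remove at most one individual from $x$. Set $S:=\sum_{|x|=1}\eta(x)$.

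The function $\indic{\eta(0)\le m+1}$ increases at rate at most $C(m+2)$. On $\{\eta(0)=m+1\}$, it decreases at rate at least $S$. Hence, for every integer $M\ge2$,
\begin{equation}\label{eqS1}
\nu(\eta(0)=m+1,\ S>M)\le C(m+2)/M .
\end{equation}

Next, let $\chi(s)$ be equal to $1$ for $s\le M$, to $2-\log s/\log M$ for $M\le s\le M^2$, and to $0$ for $s\ge M^2$. Then $0\le\chi(s-1)-\chi(s)\le2/(s\log M)$ for integers $s\ge1$. The sum $S$ decreases only by single units, at rate at most $CS$. So the mean rate of increase of $\chi(S)$ is at most $C/\log M$, and the same bound holds for its mean rate of decrease.

Consider $F:=\indic{\eta(0)\le m}\chi(S)$. Through deaths at the origin, its mean rate of increase is at least $\mu_0\,\nu(\eta(0)=m+1,\,S\le M)$. In a transition which leaves $\eta(0)$ unchanged, $F$ decreases by no more than $\chi(S)$ does. A transition which changes $\eta(0)$ can decrease $F$ only from a state with $\eta(0)\le m$ and $S\le M^2$, where such transitions have rate at most $C(m+M^2)$. Therefore
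\begin{equation}\label{eqS2}
\mu_0\,\nu(\eta(0)=m+1,\ S\le M)\le C(m+M^2)\,\nu(\eta(0)\le m)+\frac C{\log M}.
\end{equation}
Pass to the limit along the sequence in \eqref{eqS1} and \eqref{eqS2}, and then let $M\to\infty$. We get $\nu(\eta(0)=m+1)\to0$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Part (ii) is the case $k=1$ of Theorem~\ref{thmext}. For part (i), fix $\delta>0$. By Proposition~\ref{propdense} and dominated convergence, there is an equilibrium $\nu$ such that $\EE(\eta_0(0)-\xi_0(0))^+\le\delta$ when $\xi_0$ has law $\nu$ and is independent of $\eta_0$. Since $\xi_t$ has law $\nu$ for all $t$, we get from \eqref{eqcontr} that
\[
\sup_{t\ge0}\EE(\eta_t(0)-M)^+\le\delta+\int(\xi(0)-M)^+\,d\nu .
\]
Letting $M\to\infty$ and then $\delta\to0$ proves uniform integrability. The other assertions follow, because $\EE\eta_t(0)=\theta$ for all $t$.
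\end{proof}

\section{Two applications}

\subsection{The planar case}

In the plane, independent movement turns out to be the only unstable choice among concave and convex drifts.

\begin{prop}
Let $d=2$, let the offspring variance be finite, and let $g$ be concave or convex. There is a nonempty equilibrium if and only if $g$ is not linear, and then there is an equilibrium of every density.
\end{prop}

\begin{proof}
If $g$ is not linear, apply Theorem~\ref{thmmain}(i) with $\beta=1$. If $g$ is linear, individuals move as independent random walks whose symmetrization is recurrent. Such a critical branching system, started from a homogeneous Poisson field, dies out locally \cite{Kal}; see also \cite{BS}, Section~1.1. This means that $\sum_x\PP_{\delta_x}(\eta_t(0)>0)\to0$. By the branching property and a union bound, $\PP(\eta_t(0)>0)\to0$ for every homogeneous initial law.
\end{proof}

\begin{rem}
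If $\psi(\eps)\asymp\eps^{1+\beta}$ and $g$ is genuinely nonlinear, the planar population persists if and only if $\beta>2/3$. For each $\beta$, there is exactly one dimension with $d\beta\le2<(d+1)\beta$, namely $d=\lfloor2/\beta\rfloor$. In that dimension the population with drift $\eps g$ persists for every $\eps>0$ and dies out for $\eps=0$.
\end{rem}

\subsection{The relatives of a typical individual}

We equip the population with a genealogy by choosing the individual concerned by each transition uniformly among those present at the site. Every individual then branches at rate one and jumps at a bounded rate, so the initial individuals found independent critical BGW families. These families have total density $\theta$ at all times, and hence make up the whole population. A \emph{typical individual} at time $t$ is obtained by biasing the law by $\eta_t(0)/\theta$ and choosing an individual at the origin uniformly. Its \emph{relatives} are the individuals alive at time $t$ with the same ancestor at time $0$, itself included.

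\begin{prop}
Under the assumptions of Theorem~\ref{thmmain}(i), the total number of relatives of a typical individual tends to infinity in probability as $t\to\infty$. The number of its relatives in any fixed finite set is tight.
\end{prop}

\begin{proof}
Let $Y_t$ be the size at time $t$ of one family. By translation invariance, the density of individuals belonging to families of size $k$ is $\theta k\,\PP(Y_t=k)$. So the typical individual has $k$ relatives with probability $k\,\PP(Y_t=k)\le k\,\PP(Y_t>0)$, which tends to $0$. The probability that it has more than $M$ relatives in a finite set $D$ is at most $\theta^{-1}\EE[\eta_t(0)\indic{\eta_t(D)>M}]$. Since $\PP(\eta_t(D)>M)\le\theta|D|/M$, uniform integrability shows that this tends to $0$ as $M\to\infty$, uniformly in $t$.
\end{proof}

\begin{rem}
For independent movement, local finiteness of the set of relatives is Kallenberg's criterion for persistence \cite{Kal}, and it fails in the plane. The drift leaves the law of the family trees unchanged, and acts only on how they are laid out in space.
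\end{rem}

\end{document}
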